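# Local limit theorems and complete asymptotic expansions for the stationary ASEP and stochastic six-vertex model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aggarwal proved that the height of the stationary ASEP, and of the stationary stochastic six-vertex model, converges in law to the Baik–Rains distribution. We prove a local limit theorem for this height, with an expansion to all orders in $t^{-1/3}$, and we compute the first correction. This gives the exact rate of convergence. It also gives pointwise asymptotics of the two-point function, uniformly in space, where only weak convergence was known. For the ASEP we deduce the predicted $t^{-2/3}$ and $t^{-4/3}$ tails of the current correlations.

## 1. Introduction

### 1.1 Setting

Fix $\rho\in(0,1)$ and put $\chi=\rho(1-\rho)$. We treat two models together.

* **ASEP.** Particles jump right at rate $R$ and left at rate $L\ge0$, with $R-L=1$. The initial law is Bernoulli$(\rho)$. Put $q=L/R$, $\kappa=1$ and $j(r)=r(1-r)$.
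* **Stochastic six-vertex model (S6V).** A lone vertical arrow goes straight with probability $\delta_1$, and a lone horizontal arrow with probability $\delta_2$, where $0<\delta_1<\delta_2<1$. Put $q=\delta_1/\delta_2$, $\kappa=(1-\delta_1)/(1-\delta_2)$ and $j(r)=\kappa r/(1+(\kappa-1)r)$. We use the translation-invariant measure of [A, Appendix A.2] with vertical density $\rho$ and horizontal density $j(\rho)$. The particles at time $t\in\mathbb Z$ are the vertical arrows leaving row $t$.

Let $\eta_t(x)$ be the occupation variables. The height $H$ is defined by $H(0,0)=0$ and two rules: $H(x-1,t)-H(x,t)=\eta_t(x)$, and $H(x,t)-H(x,0)$ is the net flux from $x$ to $x+1$ up to time $t$. It has stationary increments and mean $\mathbb EH=tj(\rho)-x\rho$. Put
$$v=j'(\rho),\quad \sigma=\big(\tfrac12|j''(\rho)|\chi^2t\big)^{1/3},\quad \xi=x-vt,\quad w=\frac{\chi\xi}{2\sigma^2},\quad Y=\mathbb EH(x,t)-H(x,t).$$
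The two-point function is $S(x,t)=\operatorname{Cov}(\eta_t(x),\eta_0(0))$. Let $F(s,w)$ be the Baik–Rains distribution function [BR], denoted $F_{\mathrm{BR};w}(s)$ in [A]. Let $g(w)$ be its second moment.

### 1.2 Previous results

The main theorems of Aggarwal [A, Theorems 1.4 and 1.6] state that, for fixed $s$ and $w$,
$$\mathbb P(Y\le\sigma s)\longrightarrow F(s,w).\tag{1.1}$$
For TASEP ($L=0$) this is due to Ferrari and Spohn [FS1]. The order of the ASEP variance was found by Balázs and Seppäläinen [BS].

The limit (1.1) has since been extended to higher spin models [IMS1] and to convergence to the KPZ fixed point [QS, ACH]. These are statements of convergence in law. An error $O(t^{-1/3})$ in (1.1) is asserted for the ASEP, without proof, in [A, Remark 1.5]. Finite-size corrections are known for some determinantal models with non-stationary data [FF, Bo].

Van Beijeren, Kutner and Spohn [BKS] predicted that $S$ has order $t^{-2/3}$ near $x=vt$. Prähofer and Spohn [PS] conjectured the scaling form $S\approx\chi^2g''(w)/(8\sigma^2)$. The best results prove this only after integration against smooth test functions of $w$:

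* Baik, Ferrari and Péché [BFP] treat TASEP. They remark that their analysis could be refined to give pointwise convergence there, but do not carry this out.
* Landon and Sosoe [LS] treat the ASEP, and the S6V with $\delta_1<1/2$.

See also the recent account in [FG].

### 1.3 New results

Put
$$a_1=\frac14\Big(1-2\rho+\frac{\chi j'''(\rho)}{3j''(\rho)}\Big),\qquad a_2=\frac{1-2\rho}3-2a_1,$$
$$D_0(s,w)=\int_{-\infty}^sF(r,w)\,dr,\qquad D_1=a_1s\,\partial_wD_0+a_2w\,\big(D_0-s\,\partial_sD_0-2w\,\partial_wD_0\big).\tag{1.2}$$

**Theorem 1 (local limit theorem to all orders).** In both models there are a constant $B$ and smooth functions $p_n(s,w)$ with the following properties. Each $p_n$, and each of its partial derivatives, is $O(e^{B|w|^3-|s|})$. For all $N,m\ge1$ and all large $t$,
$$\Big|\sigma\,\mathbb P(Y=y)-\sum_{n=0}^{N-1}\sigma^{-n}p_n(s,w)\Big|\le C_{N,m}\,\sigma^{-N}e^{B|w|^3}(1+|s|)^{-m},\qquad s=y/\sigma,$$
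for all $x\in\mathbb Z$ with $|w|\le\log\sigma$ and all $y\in\mathbb EH+\mathbb Z$. Moreover $p_0=\partial_sF$ and $p_1=\partial_s^2D_1$.

**Corollary 2.** The following hold uniformly for bounded $w$.

(a) For $y\in\mathbb EH+\mathbb Z$ and $s=(y+\frac12)/\sigma$,
$$\mathbb P(Y\le y)=F(s,w)+\sigma^{-1}\partial_sD_1(s,w)+O(\sigma^{-2}).$$
The correction $D_1$ vanishes at $w=0$. For the ASEP with $\rho=\frac12$ it vanishes identically.

(b) The rate in (1.1) is exactly $t^{-1/3}$:
$$\sup_s|\mathbb P(Y\le\sigma s)-F(s,w)|=\sigma^{-1}\sup_s\big(\tfrac12\partial_sF+|\partial_sD_1|\big)+O(\sigma^{-2}).$$

(c) Every moment of $Y/\sigma$ has a complete asymptotic expansion in $\sigma^{-1}$.

**Theorem 3 (two-point function).** In both models there are Schwartz functions $S_n$, with $S_0=g''$ and $S_1=\partial_w^2\int s^2p_1\,ds$, such that for all $N,m\ge1$, all large $t$ and **all** $x\in\mathbb Z$,
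$$\Big|\frac{8\sigma^2}{\chi^2}S(x,t)-\sum_{n=0}^{N-1}\sigma^{-n}S_n(w)\Big|\le C_{N,m}\,\sigma^{-N}(1+|w|)^{-m}.$$

Since $S(\cdot,t)/\chi$ is the law of a second class particle, Theorem 3 is also a local limit theorem for that particle.

**Corollary 4 (long-time tails).** For the ASEP let $J_x(t)=H(x,t+1)-H(x,t)$. As $t\to\infty$,
$$\sum_x\operatorname{Cov}(J_x(t),J_0(0))-\chi v^2\sim\frac29\,\chi^{5/3}\,t^{-2/3}\int w^2g''(w)\,dw .$$
If $\rho=\frac12$, then also
$$\operatorname{Cov}(J_0(t),J_0(0))\sim-\tfrac19\,4^{-4/3}g(0)\,t^{-4/3}.$$

These two tails were predicted in [BKS] and [FS2] respectively.

The proof starts from the Fredholm determinant of [A] and takes the stationary limit exactly (§2). The main difficulty is to expand the result far into the lower tail, with errors smaller than any power of $t$ (§§3–4). That precision lets us take discrete derivatives in $y$ (§5) and in $x$ (§6).

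**Conventions.** Constants $c,C$ depend only on the model and on $\rho$, unless subscripts indicate more. We write $s_\pm=\max(\pm s,0)$ and $(a)_\infty=\prod_{n\ge0}(1-aq^n)$. Every contour integral, including those in integral operators, carries a factor $1/(2\pi i)$.

## 2. An exact formula

### 2.1 Notation

**A random shift.** Let $\Xi=M_1+M_2+M_3$ be a sum of independent integer random variables. Here $M_1,M_2\ge0$ satisfy $\mathbb P(M_i\le n)=(q^{n+1})_\infty$, and $\mathbb P(M_3=n)\propto q^{n(n-1)/2}$ on $\mathbb Z$. Euler's identities and the Jacobi triple product give
$$\mathbb P(M_2+M_3\le n)=\frac1{(-q^n)_\infty},\qquad \mathbb Ez^{\Xi}=\text{const}\cdot(1+z)\frac{(-qz)_\infty(-q/z)_\infty}{(qz)_\infty^2}.\tag{2.1}$$
This way of reading a $q$-Laplace transform is used in [IMS2]. We have $\mathbb E\Xi=\frac12+2\sum_{n\ge1}q^n/(1-q^n)$. Put
$$\tilde Y=Y+\Xi-\mathbb E\Xi .$$
Note that $|H(x,t)-H(0,t)|\le|x|$. Also $|H(0,t)|$ is at most $t$ for the S6V, and at most a Poisson variable of mean $(R+L)t$ for the ASEP. Hence, for $t\ge1$ and $|x|\le Ct$,
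$$\mathbb Ee^{c|\tilde Y|}\le e^{Ct}.\tag{2.2}$$

**Functions.** Let $h=\log(1/q)$ and $\beta=\kappa\rho/(1-\rho)$. Define
$$Q(u)=\frac1{2\sinh(u/2)},\qquad P(u)=\frac\pi h\sum_{n\in\mathbb Z}\frac1{\sin(\pi(u+2\pi in)/h)} .$$
Both are odd, with residue $1$ at $0$. The function $P$ is $2\pi i$-periodic, with poles at $h\mathbb Z+2\pi i\mathbb Z$. For $q=0$ we use its limit $P(u)=\frac12\coth(u/2)$. Let
$$\gamma(u)=\frac{(\kappa+\beta e^u)^x}{(1+\beta e^u)^t}\ \ \text{(S6V)},\qquad \gamma(u)=(1+\beta e^u)^x\exp\frac t{1+\beta e^u}\ \ \text{(ASEP)}.$$
For the S6V we assume $x,t\ge1$. For $k\in\mathbb Z$ put $y=k+1+\mathbb EH-\mathbb E\Xi$, so that $y$ runs over the lattice carrying $\tilde Y$. Define
$$G(u)=\text{const}\cdot\gamma(u)\,e^{-(k+1/2)u}\,\frac{(qe^{-u})_\infty}{(qe^u)_\infty},\qquad G(0)=1.$$

In both models $(\log\gamma)'=x\,r-t\,j(r)$, where $r=r(u)=\beta e^u/(\kappa+\beta e^u)$ and $r(0)=\rho$. Therefore
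$$\log G(u)=t\,\Omega(u)+\xi\,\Pi(u)+\Upsilon(u)-yu .\tag{2.3}$$
Here $\Upsilon(u)=O(u^3)$ depends only on $q$, while $\Omega(0)=\Pi(0)=0$ and
$$\Pi'=r-\rho,\qquad \Omega'=j(\rho)+v(r-\rho)-j(r)=\frac{c\,(e^u-1)^2}{(1+\beta e^u)(\kappa+\beta e^u)}\quad(c>0).\tag{2.4}$$

**Loops.** A *loop* is an upward oriented curve $\{\varrho(\theta)+i\theta:|\theta|\le\pi\}$, with $\varrho$ real, continuous, piecewise smooth and $2\pi$-periodic. A pair of loops $(\Gamma,\mathcal C)$ is *admissible* if
$$0<\varrho_{\mathcal C}-\varrho_\Gamma<h,\qquad \beta e^{\varrho_{\mathcal C}(\pi)}>1,\qquad \beta e^{\varrho_\Gamma(\pi)}<\kappa .\tag{2.5}$$

**Bordered determinants.** For a trace class operator $K$, a vector $\Phi$, a linear functional $\Psi$ and a scalar $\Sigma$, put
$$\begin{aligned}\mathcal D(K,\Phi,\Psi,\Sigma)&=\det(1-K)\big(\Sigma+\Psi(1-K)^{-1}\Phi\big)\\&=\Sigma\det(1-K)+\nu^{-1}\big[\det(1-K+\nu\Phi\Psi)-\det(1-K)\big].\end{aligned}\tag{2.6}$$
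The second form holds for every $\nu\neq0$ and defines $\mathcal D$ as an entire function. Since $(1-XZ)^{-1}=1+X(1-ZX)^{-1}Z$, for Hilbert–Schmidt $X,Z$ we have
$$\mathcal D(XZ,\phi,\psi,\Sigma)=\mathcal D(ZX,\,Z\phi,\,\psi X,\,\Sigma+\psi\phi).\tag{2.7}$$

### 2.2 The formula

**Proposition 5.** Let $(\Gamma,\mathcal C)$ be admissible, with $\varrho_\Gamma(0)<0<\varrho_{\mathcal C}(0)$. Put
$$V(u,u')=\int_\Gamma P(u-z)\,Q(u'-z)\,\frac{G(u')}{G(z)}\,dz,$$
$$\phi(u)=V(u,0)-P(u),\qquad\psi(u)=V(0,u)-Q(u)G(u),\qquad\Sigma=-G'(0)+V(0,0).$$
Regard $V$ as an operator and $\psi$ as a functional on $L^2(\mathcal C)$. Then
$$\mathbb E(y-\tilde Y)_+=\mathcal D(V,\phi,\psi,\Sigma).$$

*Proof.* Assume first that $q>0$. Take two-sided Bernoulli data with $b_1/(1-b_1)=\beta$ and $\kappa b_2/(1-b_2)=\beta e^{-\alpha}$, where $\alpha>0$. Here $b_2$ is the initial density on $x>0$. The density $b_1$ is used on $x\le0$ for the ASEP, and on the vertical axis for the S6V. The stationary model is $\alpha=0$.

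We use [A, Theorems 4.5 and 4.8] with $\zeta=-q^k$, writing the integration variables there as $q\beta e^u$ and $q\beta e^z$. These theorems state that
$$(e^{-\alpha})_\infty\sum_{M\ge0}\frac{e^{-\alpha M}}{(q;q)_M}\,\mathbb E_\alpha\frac1{(-q^{k+H-M})_\infty}=\det(1-A)_{L^2(\mathcal C_0)},\tag{2.8}$$
where
$$A(u,u')=\int_{\Gamma_0}\frac{\mathsf g(u)}{\mathsf g(z)}\,\frac{P(u-z)}{1-e^{z-u'}}\,dz,\qquad \mathsf g(u)=\gamma(u)e^{-ku}\frac{(e^{-\alpha-u})_\infty}{(e^u)_\infty}.$$
The pair $(\Gamma_0,\mathcal C_0)$ is any admissible pair that crosses the real axis inside $(-\alpha,0)$. For small $\alpha$ we choose it to lie between $\Gamma$ and $\mathcal C$, and to agree with them away from $\theta=0$.

Define $G_\alpha$ like $G$, with $(qe^{-\alpha-u})_\infty$ in the numerator and $G_\alpha(0)=1$. Define $V_\alpha$ and $\psi_\alpha$ from $G_\alpha$. Then $\mathsf g(u)e^{u/2}$ is a constant multiple of $G_\alpha(u)Q(u)/Q(u+\alpha)$, and
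$$\frac{Q(u)Q(z+\alpha)}{Q(u+\alpha)Q(z)}\,Q(u-z)=Q(u-z)+\frac{Q(u)Q(-\alpha-z)}{Q(\alpha)} .$$
Replacing $\mathsf g(u)$ by $\mathsf g(u')$ in $A$ does not change the determinant. It turns $A$ into
$$V_\alpha(u,u')+\frac{\varphi(u)Q(u')G_\alpha(u')}{Q(\alpha)},\qquad \varphi(u)=\int_{\Gamma_0}\frac{P(u-z)Q(-\alpha-z)}{G_\alpha(z)}\,dz .$$
Moving $\Gamma_0$ to $\Gamma$ crosses the pole $z=-\alpha$, so
$$\varphi(u)=\int_{\Gamma}\frac{P(u-z)Q(-\alpha-z)}{G_\alpha(z)}\,dz-\frac{P(u+\alpha)}{G_\alpha(-\alpha)} .$$

Let $\hat\varphi=(1-V_\alpha)^{-1}\varphi$. It extends holomorphically to the region between $\mathcal C_0$ and $\mathcal C$ through $\hat\varphi=\varphi+V_\alpha\hat\varphi$. We apply the rank-one formula and then move $\mathcal C_0$ to $\mathcal C$, crossing the pole of $Q$ at $0$:
$$\begin{aligned}Q(\alpha)\det(1-A)&=\det(1-V_\alpha)\Big(Q(\alpha)+\hat\varphi(0)-\int_{\mathcal C}QG_\alpha\hat\varphi\,du\Big)\\&=\mathcal D\big(V_\alpha,\varphi,\psi_\alpha,Q(\alpha)+\varphi(0)\big).\end{aligned}$$
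Invertibility of $1-V_\alpha$ is not needed for the resulting identity. One can run the computation with $\nu V_\alpha$ for small $\nu$, and both sides are entire in $\nu$.

Let $\alpha\downarrow0$. Then $\varphi\to\phi$ on $\mathcal C$, and $Q(\alpha)-P(\alpha)/G_\alpha(-\alpha)\to-G'(0)$. So the right side tends to $\mathcal D(V,\phi,\psi,\Sigma)$.

The law of $H$ is continuous in $\alpha$ and has uniformly exponential tails. By (2.1), $Q(\alpha)$ times the left side of (2.8) therefore tends to
$$\sum_{M\ge0}\mathbb P(M_1\le M)\,\mathbb P(M_2+M_3\le k+H-M)=\mathbb E(k+1+H-\Xi)_+=\mathbb E(y-\tilde Y)_+ .$$

For TASEP, let $L\downarrow0$ with the loops fixed. The law of $H$ is continuous in $L$ by the graphical construction. ∎

## 3. Contours

Contours like the following appear in [BCG, AB, A]. We give a short direct construction.

**Lemma 6.** There are $\delta>0$ and loops $\varrho_-,\varrho_+$, avoiding the singularities of $\Omega$, such that:

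* $\varrho_\pm(\theta)=\pm|\theta|/\sqrt3$ for $|\theta|\le\delta$;
* for $0<|\theta|\le\pi$, the pair $(\varrho_-,\varrho_+)$ satisfies (2.5), and $\pm\operatorname{Re}\Omega(\varrho_\pm(\theta)+i\theta)<0$.

*Proof.* Let $u=r+i\theta$ with $0<\theta<\pi$. By (2.4), $\arg\Omega'(u)$ is the sum of the angles subtended at $\beta e^u$ by the segments $[-1,\beta]$ and $[-\kappa,\beta]$. As $r$ increases through $\mathbb R$, this sum decreases from $2\pi$ to $0$ with nonzero derivative. Let $r_-(\theta)<r_+(\theta)$ be the points where it equals $3\pi/2$ and $\pi/2$. As a function of $r$, $\operatorname{Re}\Omega$ increases up to $r_-$, decreases up to $r_+$, and then increases.

Along either curve $r_\pm$ we have $\frac d{d\theta}\operatorname{Re}\Omega=-\operatorname{Im}\Omega'$. This is positive on $r_-$ and negative on $r_+$. Both curves start at $u=0$, because $\Omega'\sim cu^2$ there. Hence $\operatorname{Re}\Omega$ is positive at $r_-$ and negative at $r_+$. It has a unique zero $r_0(\theta)$ between them, which is continuous in $\theta$.

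As $\theta\uparrow\pi$ we have $\beta e^{r_-}\to1$ and $\beta e^{r_+}\to\kappa$. If $\kappa>1$, then on the line $\theta=\pi$ the function $\operatorname{Re}\Omega$ decreases from $+\infty$ to $-\infty$ between these limits, and $r_0$ extends continuously to its zero. If $\kappa=1$, then $r_0$ extends continuously by $\beta e^{r_0(\pi)}=1$. In that case $\operatorname{Re}\Omega$ increases on each side of $r_0(\pi)$, with limit $+\infty$ from the left and $-\infty$ from the right.

So for every $\theta\in(0,\pi]$ the sets
$$I_\pm(\theta)=\{r:\ 0<\pm(r-r_0(\theta))<h',\ \ \pm\operatorname{Re}\Omega(r+i\theta)<0\}$$
are nonempty intervals. Here $h'<h/2$ is small enough that they contain no singular point. Their unions over $\theta$ are relatively open. Since $\Omega\sim cu^3$, they contain $\pm\theta/\sqrt3$ for small $\theta$. A partition of unity gives smooth selections $\varrho_\pm(\theta)\in I_\pm(\theta)$ that equal $\pm\theta/\sqrt3$ near $0$. Extend them evenly. ∎

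From now on $t$ is large, and
$$\epsilon=1/\sigma,\quad \ell=\log\sigma,\quad \tau_0=\sigma^{1/8},\quad s=\epsilon y,\quad \Lambda=1+|w|,\qquad |w|\le\ell,\quad|s|\le\ell^2 .$$
Substitute $u=\epsilon U$, and put $G_\epsilon(U)=G(\epsilon U)$, $P_\epsilon(U)=\epsilon P(\epsilon U)$ and $Q_\epsilon(U)=\epsilon Q(\epsilon U)$. Then $\epsilon\,\mathbb E(y-\tilde Y)_+$ is given by Proposition 5 with $G_\epsilon,P_\epsilon,Q_\epsilon$ in place of $G,P,Q$.

By (2.3) and (2.4),
$$\log G_\epsilon=f+\sum_{n\ge1}\epsilon^nf_n,\qquad f(U)=\frac{U^3}3+wU^2-sU,\qquad f_1(U)=a_1U^4+\frac{1-2\rho}3\,wU^3 .$$
Each $f_n$ is a polynomial in $(U,w)$ of degree at most $n+3$ and does not involve $s$. For $|U|\le3\tau_0$ the sum over $n$ is $O(\epsilon^{1/2})$. In that range, therefore,
$$G_\epsilon^{\pm1}=e^{\pm f}\Big(\sum_{n<N}\epsilon^n\pi_n^\pm(U,w)+O_N\big(\epsilon^N(\Lambda+|U|)^{4N}\big)\Big),\tag{3.1}$$
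with polynomials $\pi_0^\pm=1$, $\pi_1^\pm=\pm f_1$, and so on. In the same range, each of $P_\epsilon$ and $Q_\epsilon$ has a convergent expansion of the form
$$\frac1U+\sum_{n\ge1}c_n\epsilon^{2n}U^{2n-1}.\tag{3.2}$$
With $\zeta=U+w$ and $\varsigma=s+w^2$ we have
$$f(U)=f(-w)+\frac{\zeta^3}3-\varsigma\zeta,\qquad f(-w)=\frac23w^3+sw .\tag{3.3}$$

For $1\le d\le|w|+2$ define loops $\mathcal L_\pm(d)$ by
$$U=-w\pm\Big(d+\frac{(|\tau|-\tau_0)_+}{\sqrt3}\Big)+i\tau,\qquad|\tau|\le\delta\sigma,$$
continued for $\delta\sigma\le|\tau|\le\pi\sigma$ by a real translate of $\varrho_\pm$. In the variable $u$ this translation is $o(1)$. So every pair $(\mathcal L_-(d),\mathcal L_+(d'))$ is admissible, and $P_\epsilon(U-Z)$ and $Q_\epsilon(U-Z)$ are uniformly bounded for $Z\in\mathcal L_-(d)$ and $U\in\mathcal L_+(d')$.

We call the loops with $d=1$ *near*, and those with $d=|w|+2$ *far*. The far loops pass on opposite sides of $0$, at distance at least $2$, and $P_\epsilon,Q_\epsilon$ are bounded on them.

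After decreasing $\delta$, we have
$$|G_\epsilon(U)|^{\pm1}\le e^{-\tau^2/4}\qquad\text{for }U\in\mathcal L_\pm(d),\ |\tau|\ge\tau_0 .\tag{3.4}$$
To see this, suppose first that $|\tau|\le\delta\sigma$, and let $r=|\operatorname{Re}\zeta|\in[1,|\tau|]$. By (3.3), $\pm\operatorname{Re}f\le-\frac23r\tau^2+O(\ell^3r)$. Also $\log G_\epsilon-f=O(\epsilon\tau^4)$. Finally $\epsilon\tau^2\le4\delta r$: for $|\tau|\le2\tau_0$ the left side is $o(1)$, and otherwise $r\ge|\tau|/4$. This gives (3.4) in that range. For $|\tau|\ge\delta\sigma$, Lemma 6 and (2.3) give $\pm\log|G|\le-ct+O(|\xi|+|y|+1)\le-c\sigma^3$, which is stronger.

## 4. Expansion of the bordered determinant

Apply Proposition 5 with the far loops. In the operator $V$, though not in $\phi,\psi,\Sigma$, the $Z$-integral can be moved to $\mathcal L_-(1)$. Then $V=\mathsf P\mathsf Q$, where
$$\mathsf P(U,Z)=P_\epsilon(U-Z)/G_\epsilon(Z),\qquad\mathsf Q(Z,U)=Q_\epsilon(U-Z)\,G_\epsilon(U).$$
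By (2.7),
$$\epsilon\,\mathbb E(y-\tilde Y)_+=\mathcal D(K,\Phi,\Psi,\tilde\Sigma),\qquad K=\mathsf{QP},\quad\Phi=\mathsf Q\phi,\quad\Psi=\psi\mathsf P,\quad\tilde\Sigma=\Sigma+\psi\phi .\tag{4.1}$$
In $K$ we also move the $U$-integral to $\mathcal L_+(1)$, so that $K$ involves only the near loops.

Parametrize all loops by $\tau$ and extend by zero. All objects then live on the fixed space $\mathcal H=L^2(\mathbb R,e^{-|\tau|}d\tau)$. A kernel $k(\tau,\tau')$ has squared Hilbert–Schmidt norm $\iint|k|^2e^{|\tau'|-|\tau|}\,d\tau\,d\tau'$ on this space.

Say that $X$ *has an expansion with weight* $\mathcal W(s,w)$ if there are $X_n(s,w)$, independent of $\epsilon$, such that for all $n$ and $N$
$$\|X_n\|\le C_n\mathcal W,\qquad\Big\|X-\sum_{n<N}\epsilon^nX_n\Big\|\le C_N\epsilon^N\mathcal W .$$

**Lemma 7.** The operator $K$ has an expansion in trace norm with weight $e^{-2s}$. Each of $\Phi$, $\Psi$ and $\tilde\Sigma-s$ has an expansion with weight $\exp(C\Lambda^3+C\Lambda s_--2s_+)$.

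*Proof.* Where all variables have $|\tau|\le\tau_0$, the loops are vertical, and we insert (3.1) and (3.2). We define the coefficients by the resulting expressions on the full vertical lines. The regions where some $|\tau|>\tau_0$ contribute $O_N(e^{C\ell^3-\tau_0/3})$, by (3.4) and the weight in $\mathcal H$. This is negligible, because the stated weights are at least $e^{-2\ell^2}$.

On the near lines, (3.3) gives $|e^{\pm(f-f(-w))}|=e^{1/3-\tau^2-s-w^2}$. The factor $e^{-\tau^2-w^2}$ absorbs all polynomial factors. So $e^{-f(-w)}\mathsf Q$ and $e^{f(-w)}\mathsf P$, taken on the near loops, have Hilbert–Schmidt expansions with weight $e^{-s}$. Their product is $K$.

Each of $\Phi$, $\Psi$ and $\tilde\Sigma-s$ is a finite sum of terms containing one, two or three factors $G_\epsilon(U)$ or $1/G_\epsilon(Z)$. On every line involved,
$$|e^{\pm f(U)}|\le\exp(C\Lambda^3\mp s\operatorname{Re}U-\tau^2).$$
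In each term, $\sum\operatorname{Re}U-\sum\operatorname{Re}Z$ lies between $2$ and $C\Lambda$. Indeed, every far variable contributes at least $2$. A factor on a near line occurs only in $\Psi$, where it is paired with a far $U$, and there $\operatorname{Re}(U-Z)=|w|+3$. This gives the second weight. ∎

These weights grow exponentially as $s\to-\infty$. The next lemma compensates for this. It is a perturbation-stable form of Widom's bound $\det(1-A)\le e^{-\operatorname{tr}A}$ [W], which was also used in [BFP].

**Lemma 8.** If $s\le0$ and $\|E\|_1\le\frac12e^{-2|s|}$, then
$$|\det(1-K_0-E)|\le C\exp\big(C|w|^3-c|s|^{3/2}\big).$$

*Proof.* We first show that if $0\le A\le1$, and $A$ and $E'$ are trace class, then
$$|\det(1-A-E')|\le\exp\big(-\operatorname{tr}A+e\|E'\|_1\big).\tag{4.2}$$
By approximation it suffices to treat matrices, with $A=\operatorname{diag}(\lambda_i)$. Expanding in principal minors,
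$$\det(1-A-E')=\sum_I(-1)^{|I|}\det E'_I\prod_{i\notin I}(1-\lambda_i).$$
The product is at most $e^{|I|-\operatorname{tr}A}$. Also $\sum_{|I|=n}|\det E'_I|\le\|\wedge^nE'\|_1\le\|E'\|_1^n/n!$. This proves (4.2).

In the leading term of $\mathsf Q$, write $(\zeta-\zeta')^{-1}=\int_0^\infty e^{-r(\zeta-\zeta')}dr$. This factors $K_0=XZ$ through $L^2(\mathbb R_+)$, where $X(\zeta',r)=e^{r\zeta'}$. The Hilbert–Schmidt norms satisfy $\|X\|_2\|Z\|_2\le Ce^{2|s|}$. The reversed product is
$$ZX(r,r')=\int_{\operatorname{Re}\zeta=1}\int_{\operatorname{Re}\zeta'=-1}\frac{e^{\zeta^3/3-(\varsigma+r)\zeta}}{e^{\zeta'^3/3-(\varsigma+r')\zeta'}}\,\frac{d\zeta'\,d\zeta}{\zeta-\zeta'}=K_{\mathrm{Ai}}(\varsigma+r,\varsigma+r').$$
The Airy kernel is an orthogonal projection on $L^2(\mathbb R)$, so $A=ZX$ satisfies $0\le A\le1$. Moreover
$$\operatorname{tr}A=\int_\varsigma^\infty(r-\varsigma)\operatorname{Ai}(r)^2\,dr\ge c\,\varsigma_-^{3/2}-C\ge c|s|^{3/2}-C|w|^3-C .$$
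Finally,
$$\det(1-K_0-E)=\det(1-E)\,\det\big(1-A-ZE(1-E)^{-1}X\big).$$
The first factor is at most $e^{1/2}$ in modulus, and $\|ZE(1-E)^{-1}X\|_1\le C$. Apply (4.2). ∎

**Proposition 9.** There are constants $B,c>0$ and smooth functions $D_n(s,w)$ on $\mathbb R^2$ with the following properties. Put $\omega=\exp(B|w|^3-cs_-^{3/2}-|s|)$. For $|w|\le\ell$ and $-\ell^{3/4}\le s\le\ell^2$,
$$\Big|\epsilon\,\mathbb E(y-\tilde Y)_+-\sum_{n<N}\epsilon^nD_n(s,w)\Big|\le C_N\epsilon^N\omega .\tag{4.3}$$
For $s\ne0$, the functions $D_0-s_+,D_1,D_2,\dots$ and each of their partial derivatives are $O(\omega)$.

We show in §5 that $D_0$ and $D_1$ are the functions in (1.2).

*Proof.* Let $X=(K,\Phi,\Psi,\tilde\Sigma)$, with coefficients $X_n$ from Lemma 7. For complex $\lambda$ put
$$X(\lambda)=\sum_{n<N}\lambda^nX_n+(\lambda/\epsilon)^N\Big(X-\sum_{n<N}\epsilon^nX_n\Big),\qquad b(\lambda)=\mathcal D(X(\lambda)).$$
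Then $b$ is entire, and $b(\epsilon)$ is the quantity (4.1). For $n<N$, the $n$th Taylor coefficient of $b$ depends only on $X_0,\dots,X_n$. Call it $D_n$.

Let $|\lambda|\le\lambda_0:=c_Ne^{-4s_-}$, with $c_N$ small. Suppose $s\le0$. Lemma 7 gives $\|K(\lambda)-K_0\|_1\le\frac18e^{-2|s|}$. Use the second form of (2.6), with $\nu$ chosen so that $\|\nu\Phi(\lambda)\Psi(\lambda)\|_1=\frac18e^{-2|s|}$. Lemmas 7 and 8, followed by Young's inequality, give
$$|b(\lambda)|\le C_N\exp\big(C\Lambda^3+C\Lambda|s|-c|s|^{3/2}\big)\le C_N\exp\big(C|w|^3-c|s|^{3/2}\big).\tag{4.4}$$
For $s\ge0$, Lemma 7 and (2.6) give directly
$$|b(\lambda)-s|\le C_N\exp\big(C|w|^3-\tfrac32s\big).\tag{4.5}$$
The constants in these exponents do not depend on $N$.

In the stated range of $s$ we have $e^{4s_-}=\sigma^{o(1)}$, so $\epsilon\le\lambda_0/2$ for large $t$. Cauchy's estimate bounds the Taylor remainder at $\lambda=\epsilon$ by $2(\epsilon/\lambda_0)^N$ times the bound (4.4) or (4.5). The factor $e^{4Ns_-}$ is absorbed by halving $c$. This proves (4.3).

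It remains to bound the derivatives. Written in the variable $\zeta$ on fixed vertical lines, the $X_n$ are holomorphic in $(s,w)$. By Cauchy's theorem they do not change under small shifts of the far lines. Move $(s,w)$ in $\mathbb C^2$ by at most $c_Ne^{-4s_-}/(\Lambda+|s|)$. Then $\varsigma$ and $f(-w)$ change by $O(c_Ne^{-4s_-})$. So the bounds on the $X_n$ persist, and for $s\le0$ the operator $K_0$ changes by at most $\frac18e^{-2|s|}$ in trace norm.

Hence (4.4) and (4.5) hold for $\mathcal D(\sum_{n<N}\lambda^nX_n)$ on this polydisc. Cauchy's estimates in $(\lambda,s,w)$ finish the proof, with $B$ any constant larger than the $C$ in (4.4) and (4.5). ∎

## 5. Proofs of Theorem 1 and Corollary 2

Write $\mathcal O_N$ for a quantity bounded by $C_{N,m}\epsilon^Ne^{B|w|^3}(1+|s|)^{-m}$ for every $m$.

**Step 1: all values of $s$.** Put $\Theta(y)=\epsilon\,\mathbb E(y-\tilde Y)_+-s_+$. Since $\mathbb E\tilde Y=0$, this function is nonnegative, increasing for $y\le0$ and decreasing for $y\ge0$.

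At the two extreme lattice points of the window $-\ell^{3/4}\le s\le\ell^2$, Proposition 9 gives
$$\Theta\le C\exp(B|w|^3-c\ell^{9/8}).$$
The factor $e^{-c\ell^{9/8}}$ is smaller than any power of $\epsilon$. By monotonicity, $\Theta=\mathcal O_N$ outside the window as long as $|y|\le\sigma^4$. For $|y|\ge\sigma^4$, (2.2) gives $\Theta\le Ce^{-c|y|}$. Also $\omega=\mathcal O_N$ outside the window. Hence, for all lattice points $y$ and all $N$,
$$\epsilon\,\mathbb E(y-\tilde Y)_+=\sum_{n<N}\epsilon^nD_n(s,w)+\mathcal O_N .\tag{5.1}$$

**Step 2: differences.** The second difference of $\mathbb E(y-\tilde Y)_+$ in $y$ is $\mathbb P(\tilde Y=y)$. Use (5.1) to order $N+2$ and Taylor's formula. This gives
$$\sigma\,\mathbb P(\tilde Y=y)=\sum_{n<N}\epsilon^n\tilde p_n(s,w)+\mathcal O_N .$$
Each $\tilde p_n$ is a finite linear combination of $s$-derivatives, of order at least two, of $D_0,\dots,D_n$. In particular $\tilde p_0=\partial_s^2D_0$ and $\tilde p_1=\partial_s^2D_1$.

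**Step 3: removing the shift.** Let $T\varphi(y)=\mathbb E\varphi(y-\Xi+\mathbb E\Xi)$. Then $T$ maps the mass function of $Y$ to that of $\tilde Y$. On smooth functions of $s=\epsilon y$, Taylor's formula shows that $T$ acts as the asymptotic series
$$\sum_{n\ge0}\frac{\mathbb E(\mathbb E\Xi-\Xi)^n}{n!}(\epsilon\partial_s)^n=1+\tfrac12\operatorname{Var}(\Xi)\,\epsilon^2\partial_s^2+\cdots .$$
Define $\sum\epsilon^np_n$ by applying the formal inverse of this series to $\sum\epsilon^n\tilde p_n$. Then $p_0=\tilde p_0$ and $p_1=\tilde p_1$, and the $p_n$ satisfy the bounds stated in Theorem 1. Put
$$e(y)=\sigma\,\mathbb P(Y=y)-\sum_{n\le N}\epsilon^np_n(\epsilon y,w).$$
Since $\Xi$ has exponential tails, $Te=\mathcal O_{N+1}$.

By (2.1), $\mathbb Ez^\Xi/(1+z)$ is holomorphic and nonzero near $|z|=1$. Its reciprocal has exponentially decaying Laurent coefficients. Convolving $Te$ with them gives
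$$e(y)+e(y+1)=\mathcal O_{N+1}.$$
Since $e(y)\to0$ as $y\to\pm\infty$, we can recover $e(y)$ as an alternating sum of these quantities. We sum towards $+\infty$ if $y\ge0$ and towards $-\infty$ otherwise. This costs one factor $\sigma$, so $e=\mathcal O_N$. The expansion in Theorem 1 follows.

**Step 4: the leading term.** Summing over $y$ shows that $Y/\sigma$ converges in law to the density $\partial_s^2D_0$. By (1.1), this density is $\partial_sF$. Both $D_0$ and $\partial_sD_0$ vanish at $s=-\infty$, so $D_0$ is as in (1.2).

**Step 5: the first correction.** Consider the expression in Proposition 5 with $P=Q=1/U$ and $G=e^f$, on the far vertical lines. By (2.7) and Cauchy's theorem, it equals $D_0$.

For a polynomial $\pi$ with $\pi(0)=0$, replace $G^{\pm1}$ by $e^{\pm f}(1\pm\lambda\pi)$, and replace $-G'(0)$ by $s-\lambda\pi'(0)$. Let $\mathcal I[\pi]$ be the derivative of the expression at $\lambda=0$. The map $\mathcal I$ is linear. Since (3.2) has no term of order $\epsilon$, we have $D_1=\mathcal I[f_1]$. Clearly $\mathcal I[U]=-\partial_sD_0$ and $\mathcal I[U^2]=\partial_wD_0$. We claim that
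$$\mathcal I[Uf']=D_0,\qquad\mathcal I[U^2f']=0 .\tag{5.2}$$

It suffices to prove this with the operator $V$ replaced by $\nu V$ for small $\nu$. Then $\log\det(1-\nu V)$ is a series in the traces $\operatorname{tr}V^n$. The second factor in (2.6) is $s+V(0,0)+\sum_n\nu^n\psi V^n\phi$. Apart from $s$, all these terms are signed sums of integrals
$$\int\prod_ie^{\pm f(U_i)}\prod_i\frac1{U_i-U_{i+1}}$$
over the vertices of a cycle. In the traces every vertex is integrated. In the other terms exactly one vertex is frozen at $0$.

Varying in the direction $\pi=U^nf'$ inserts the factor $\sum_i\pm U_i^nf'(U_i)$. Integration by parts replaces this factor by
$$\sum_{\text{edges}}\frac{U_i^n-U_{i+1}^n}{U_i-U_{i+1}}-\sum_{\text{integrated }i}nU_i^{n-1}.$$
For $n=2$ this is $0$. For $n=1$ it is $0$ in the traces and $1$ in the other terms. The term $s$ varies by $-\pi'(0)$, which is $s$ for $n=1$ and $0$ for $n=2$. This proves (5.2).

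Since $f'=U^2+2wU-s$,
$$f_1=a_1\,(U^2f'+sU^2)+a_2w\,(Uf'-2wU^2+sU).$$
Applying $\mathcal I$ gives the formula for $D_1$ in (1.2). Theorem 1 is proved. ∎

*Proof of Corollary 2.* For (a), sum Theorem 1 with $N=2$, using the midpoint rule. At $\rho=\frac12$ the symmetry $\eta(x)\mapsto1-\eta(1-x)$ of the ASEP shows that $F$ is even in $w$. Hence $D_1(s,0)=0$. For the ASEP at $\rho=\frac12$ we have $a_1=a_2=0$.

For (b), write $\sigma s=y+\theta$ with $y\in\mathbb EH+\mathbb Z$ and $0\le\theta<1$. By (a),
$$\mathbb P(Y\le\sigma s)-F(s,w)=\epsilon\big(\partial_sD_1+(\tfrac12-\theta)\partial_sF\big)+O(\epsilon^2).$$
Take the supremum over $y$ and $\theta$.

For (c), Theorem 1 and the Poisson summation formula give, for $|w|\le\ell$,
$$\mathbb E(Y/\sigma)^m=\sum_{n<N}\epsilon^n\int s^mp_n(s,w)\,ds+O_{N,m}\big(\epsilon^Ne^{B|w|^3}\big).\tag{5.3}$$
∎

## 6. The two-point function

Let $\mathcal V(x,t)=\operatorname{Var}H(x,t)$, and let $\Delta$ denote the centred second difference. Polarization and stationarity of increments give the standard identities
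$$S(x,t)=\tfrac12\Delta_x\mathcal V(x,t),\qquad\operatorname{Cov}(J_x(t),J_0(0))=\tfrac12\Delta_t\mathcal V(x,t).\tag{6.1}$$
A unit step in $x$ changes $w$ by $\chi\epsilon^2/2$. Use (5.3) with $m=2$ to order $N+4$, and Taylor's formula. For $|w|\le\ell-1$ this gives
$$\frac{8\sigma^2}{\chi^2}S(x,t)=\sum_{n<N}\epsilon^nS_n(w)+O_N\big(\epsilon^Ne^{B|w|^3}\big).\tag{6.2}$$
Here $S_0$ and $S_1$ are as in Theorem 3. Each $S_n$ and each of its derivatives is $O(e^{B|w|^3})$. This already proves the expansion for bounded $w$. It remains to make it uniform.

Couple two copies of the process that differ initially only at $0$. Use the basic coupling for the ASEP and the two-class coupling of [A2, §2] for the S6V. The single discrepancy is the second class particle $X_t$, and conditioning on $\eta_0(0)$ gives
$$S(x,t)=\chi\,\mathbb P(X_t=x).\tag{6.3}$$
In the ASEP this particle jumps at bounded rate. In the S6V it passes horizontally through each vertex with conditional probability at most $\delta_2$. Hence
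$$\mathbb P(|X_t|\ge r)\le e^{-cr}\qquad\text{for }r\ge Ct .\tag{6.4}$$

**Lemma 10.** There are constants $w_0$ and $c_*$ such that, for $w_0\le|w|\le\ell$,
$$\mathcal V(x,t)=\chi|\xi|+c_*+O\big(\sigma^6e^{-|w|^3/20}\big).$$

*Proof.* Let $w\ge w_0$ and $|s|\le w^2/2$. Use Proposition 5 with the far loops, whose vertical parts are $\operatorname{Re}U=2$ and $\operatorname{Re}Z=-2w-2$. On the first, $\operatorname{Re}f\le Cw^2-\tau^2$. By (3.3),
$$f(U)+f(-2w-U)=2f(-w)\ge w^3/3 .$$
So on the second, $-\operatorname{Re}f\le Cw^2-w^3/3-\tau^2$.

Together with (3.4), this shows that the operator $V$ in trace norm, and also $V(\cdot,0)$, $V(0,\cdot)$ and $V(0,0)$, are $O(e^{Cw^2-w^3/3})$ in the rescaled variables. The remaining ingredients are $O(e^{Cw^2})$. Therefore
$$\mathbb E(y-\tilde Y)_+=y+\int_{\mathcal C}PQG\,du+O(\sigma e^{-w^3/4}).$$

Let $I_\pm(y)$ be the integral of $PQG$ over the segment $u=\epsilon(\pm w/4+i\tau)$, $|\tau|\le\tau_0$. The horizontal segments joining their ends contribute $O(e^{-c\tau_0^2})$. The residue of $PQG$ at $0$ is $-y$. So for $|s|\le w^2/2$,
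$$\mathbb E(\tilde Y-y)_+=I_+(y)+O(\sigma e^{-w^3/4}),\qquad\mathbb E(y-\tilde Y)_+=I_-(y)+O(\sigma e^{-w^3/4}).\tag{6.5}$$

On the two segments, and for every real $s$, we have $|G_\epsilon|\le2|e^f|$ and $\operatorname{Re}f\le w^3/14\mp sw/4-\tau^2$. Thus the sum of $|I_\pm(y)|$ over lattice points with $\pm s\ge w^2/2-\epsilon$ is $O(\sigma^2e^{-w^3/20})$. By (6.5), monotonicity and (2.2), as in Step 1, the corresponding sums of the left sides of (6.5) are $O(\sigma^6e^{-w^3/20})$.

Fix a lattice point $y_0$ with $|y_0|\le1$. Then
$$\mathbb E(\tilde Y-y_0)^2=\mathbb E(\tilde Y-y_0)_++2\sum_{y>y_0}\mathbb E(\tilde Y-y)_++\mathbb E(y_0-\tilde Y)_++2\sum_{y<y_0}\mathbb E(y-\tilde Y)_+ .$$
Replace the terms by $I_\pm(y)$, at total cost $O(\sigma^6e^{-w^3/20})$. The function $G$ depends on $y$ only through $e^{-yu}$, and
$$1+2\sum_{n\ge1}e^{\mp nu}=\pm\coth(u/2)\qquad\text{for }\pm\operatorname{Re}u>0.$$
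Closing the rectangle, we obtain the residue at $0$ of $\coth(u/2)PQG$, with $G$ taken at $y=y_0$. The function $\coth(u/2)P(u)Q(u)$ is odd, with leading term $2u^{-3}$. So this residue is $G''(0)=\chi\xi+y_0^2$ plus a constant depending only on $q$. Since $\mathbb E(\tilde Y-y_0)^2=\mathcal V+\operatorname{Var}\Xi+y_0^2$, the lemma follows for $w>0$.

For $w\le-w_0$ the two loops exchange roles, and the surviving integral is $V(0,0)$. The substitution $u=-z$ turns it into the integral above, with $G(u)$ replaced by $1/G(-u)$. This replaces $w$ by $-w$ in $f$, and $\xi$ by $-\xi$ in the residue. The same argument applies. ∎

*Proof of Theorem 3.* By Lemma 10, $\mathcal V(x+1,t)-\mathcal V(x,t)$ equals $\chi\operatorname{sgn}w$, up to the error stated there. Sum the first identity in (6.1) over the $x$ with $|w|<W$. By (6.3), $S\ge0$ and $\sum_xS=\chi$. Therefore
$$\sum_{x:\,|w|\ge W}S(x,t)\le C\sigma^6e^{-cW^3}\qquad(0\le W\le\ell-1).\tag{6.6}$$

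*The $S_n$ are Schwartz functions.* Fix $n$, a small $\theta>0$ and a large integer $M$. Given a real $w$ with $|w|$ large, choose an integer time $t_1$ whose scale satisfies $\epsilon_1\asymp e^{-\theta|w|^3}$. The times $t_i=i^3t_1$, $1\le i\le M$, have scales $\epsilon_1/i$, and for each of them $|w|+2\le\ell$.

Let $w'$ be a value corresponding to an integer site at time $t_i$, with $|w'-w|\le1$. Then (6.2) and (6.6) give
$$\Big|\sum_{m<M}(\epsilon_1/i)^mS_m(w')\Big|\le C_M\big(\epsilon_1^{-8}e^{-c|w|^3}+\epsilon_1^Me^{2B|w|^3}\big).$$
These values $w'$ have spacing of order $\epsilon_1^2$. Lagrange interpolation at $M$ consecutive ones around $w$, with the bound on the $M$th derivatives of the $S_m$, gives the same estimate at $w$ itself. Inverting the Vandermonde matrix $(i^{-m})$ gives
$$|S_n(w)|\le C_M\big(\epsilon_1^{-n-8}e^{-c|w|^3}+\epsilon_1^{M-n}e^{2B|w|^3}\big).$$
Take $\theta=c/(2n+16)$, and then take $M$ large. We obtain
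$$|S_n(w)|\le C_ne^{-c|w|^3/2}.\tag{6.7}$$
For derivatives, use the interpolation inequality
$$|S_n^{(m)}(w)|\le C_M\big(d^{-m}\sup|S_n|+d^{M-m}\sup|S_n^{(M)}|\big),$$
with suprema over $[w-d,w+d]$. Take $d=e^{-\theta|w|^3}$ with $\theta$ small, and then $M$ large. Thus $S_n$ is a Schwartz function.

*Uniformity.* Fix $N$ and $m$, and let $A$ be a large constant.

If $|w|^3\le A\ell$, use (6.2) to an order $N'\ge N+BA+1$. The error is $O(\epsilon^{N+1})$, which is $O(\epsilon^N(1+|w|)^{-m})$ in this range. The terms with $N\le n<N'$ are controlled by (6.7).

If $|w|^3>A\ell$, each term on the left side of Theorem 3 is separately $O(\epsilon^N(1+|w|)^{-m})$ once $A$ is large. For the $S_n$ this follows from (6.7). For $S$ it follows from (6.6) with $W=(A\ell)^{1/3}$ when $|w|\le\sigma^2$, and from (6.4) when $|w|>\sigma^2$. ∎

*Proof of Corollary 4.* For the ASEP, $\mathcal V(x,t)=\chi\,\mathbb E|X_t-x|$ and $\mathbb EX_t=vt$; see [BS, §2]. For integers $|X|\le n$ we have $\sum_{|x|\le n}|X-x|=n(n+1)+X^2$. So (6.1) and (6.4) give
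$$\sum_x\operatorname{Cov}(J_x(t),J_0(0))=\tfrac12\chi\,\Delta_t\mathbb EX_t^2=\chi v^2+\tfrac12\Delta_t\sum_x\xi^2S(x,t).$$
Here $\sigma=\chi^{2/3}t^{1/3}$. By Theorem 3 and Poisson summation, $\sum_x\xi^2S(x,t)$ has a complete expansion in powers of $t^{-1/3}$, with leading term $\chi^{5/3}t^{4/3}\int w^2g''$. This integral is positive, because Theorem 3 and (6.3) show that $g''\ge0$ and $\int g''=4$.

The remainder can be made smaller than any power of $t$, so $\Delta_t$ may be applied term by term. This gives the first claim.

If $\rho=\frac12$, then $x=0$ corresponds to $w=0$. By (5.3), $\mathcal V(0,t)$ has a complete expansion with leading term $4^{-4/3}g(0)t^{2/3}$. Applying $\frac12\Delta_t$ gives the second claim. ∎
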